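\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\hh}{\mathsf{H}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Diff}{Diff}
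\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Var}{Var}
\newcommand{\sign}{\mathsf{sign}}

\title{\bf Annihilators of finite dimensional representations of rational Cherednik algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The associated graded ideal of the annihilator of a finite dimensional simple module is determined for the spherical rational Cherednik algebra of type $\mathbf A$, at every parameter $m/n$. The quotient algebra quantizes the functions on an explicit Cohen--Macaulay thickening of the punctual Hilbert scheme, and its bigraded character is computed. The Hilbert scheme conjectures of Berest, Etingof and Ginzburg, and Haiman's theorem on diagonal coinvariants, are extended from $1/n$ to all $m/n$. It is also shown that a symmetry of high tensor powers of these modules, predicted by Gorsky, Gukov and Sto\v si\'c, does not exist for large torus knots.
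\end{abstract}

\section{Main results}

\subsection{Preliminaries}
Let $m\ge1$ and $n\ge2$ be coprime integers. Put $c=m/n$ and $W=S_n$, and let $\h$ be the reflection representation of $W$. The rational Cherednik algebra $\hh=\hh_c$ of \cite{EG} is generated by $W$ and by two commuting families $x_1,\dots,x_n$ and $y_1,\dots,y_n$. Each family is permuted by $W$, and
$$
\textstyle\sum_i x_i=\sum_i y_i=0,\qquad [y_i,x_j]=-\frac1n+c\,s_{ij}\quad(i\ne j).
$$
We write $\e$ and $\e_-$ for the trivial and sign idempotents, $A=\C[\h]^W$, and $\bh$ for the Euler element, so that $[\bh,x_i]=x_i$ and $[\bh,y_i]=-y_i$.

Berest, Etingof and Ginzburg \cite[\S1]{BEG} proved that $\hh$ has exactly one finite dimensional simple module. It is a graded quotient $L=L_c=\C[\h]/I_c$ of the polynomial representation, and
\begin{equation}\label{dims}
\dim L=m^{n-1},\qquad \dim \e L=\Cat_{m,n}:=\frac{(m+n-1)!}{m!\,n!}.
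\end{equation}
Up to the sign of $c$, there are no other finite dimensional simple modules in type $\mathbf A$.

Let $J\subset\hh$ be the annihilator of $L$. The quotient $\hh/J$ is the matrix algebra $\End L$, so the information lies in its filtration. Let $F_k\hh$ consist of the elements of degree at most $k$ in the $y_i$. By the PBW theorem, $\gr(\hh\e)=\C[\h\oplus\h^*]$. This ring is bigraded, and in characters we give $x_i$ the weight $q$ and $y_i$ the weight $t$. As $J$ is stable under $\operatorname{ad}\bh$, the ideal $\gr(J\e)$ is bigraded. For the same reason, the filtration by total degree in $x$ and $y$ produces the same ideal.

\subsection{The annihilator}
Given a polynomial $\xi\in\C[z]$, define a homomorphism
$$
\ev_\xi:\C[\h\oplus\h^*]\to\C[\h],\qquad x_i\mapsto x_i,\quad y_i\mapsto \xi(x_i)-\tfrac1n\textstyle\sum_j\xi(x_j).
$$
It restricts a function of $n$ points in the plane to the configurations that lie on a translate of the graph of $\xi$. For an ideal $K\subset\C[\h]$ put
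$$
K^\sharp=\{u\in\C[\h\oplus\h^*]\ :\ \ev_\xi(u)\in K\ \text{ for all }\xi\in\C[z]\}.
$$

For $A$-modules $M,M'$, let $\Diff^k(M,M')$ be the space of differential operators of order $\le k$ in the sense of Grothendieck. These are the linear maps whose $(k+1)$-fold commutators with elements of $A$ vanish. If $M$ and $M'$ are graded and finite dimensional, these spaces exhaust $\Hom_\C(M,M')$. We then write $\gr\Hom_\C(M,M')$ for the associated graded space.

\begin{theorem}\label{ann}
{\rm(i)} One has $\gr(J\e)=I_c^\sharp$. In particular, $\gr(\e J\e)=(I_c^\sharp)^W$.

{\rm(ii)} For every $k$, the image of $F_k\hh\e$ in $\Hom_\C(\e L,L)$ is $\Diff^k(\e L,L)$. In particular, $\e\hh\e/\e J\e$ is, as a filtered algebra, the algebra of all differential operators on the fat point $\Spec\e L$.
\end{theorem}

Generators of $I_c$ are known explicitly, see \eqref{dunkl}. Thus (i) describes the ideal without reference to the Cherednik algebra.

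\subsection{Character formula}
We view a Young diagram $\mu$ as a subset of $\Z_{\ge0}^2$. The arm of a box $(i,j)$ is measured in the $i$-direction and its leg in the $j$-direction. Put
$$
B_\mu=\sum_{(i,j)\in\mu}q^it^j,\qquad
\omega_\mu=\frac{(1-q)(1-t)\prod_{(i,j)\in\mu\smallsetminus\{(0,0)\}}(1-q^it^j)}
{\prod_{\square\in\mu}(1-q^{\mathrm{arm}+1}t^{-\mathrm{leg}})(1-q^{-\mathrm{arm}}t^{\mathrm{leg}+1})}.
$$
For a symmetric function $f$, we write $f[B_\mu]$ for its value at the monomials of $B_\mu$.

\begin{theorem}[Character formula]\label{char}
For $\lambda\vdash n$, the bigraded multiplicity of the corresponding simple $S_n$-module in $\gr(\hh\e/J\e)$ equals $\sum_{\mu\vdash m}\omega_\mu\, s_\lambda[B_\mu]$. The bigraded dimension of $\gr(\e\hh\e/\e J\e)$ is
$$
\chi_{m,n}(q,t)=\sum_{\mu\vdash m}\omega_\mu\, h_n[B_\mu]=\sum_{\mu\vdash n}\omega_\mu\, h_m[B_\mu].
$$
\end{theorem}

For example, in terms of Schur functions of $(q,t)$,
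$$
\chi_{3,2}=1+s_2,\qquad \chi_{4,3}=1+s_2+s_3+s_4+s_{22}+s_{41}+s_6 .
$$

\subsection{Geometric realization}
Let $X_n$ be the Hilbert scheme of subschemes of $\C^2$ of length $n$ with barycenter $0$. Let $X_n^o\subset X_n$ be the punctual Hilbert scheme. On $X_n$ we have the tautological bundle $\cB$ of rank $n$, its quotient $\cB'=\cB/\cO$, the line bundle $\cL=\wedge^n\cB$, and the Procesi bundle $\cP$. The ideals $(P(x),\,y-\xi(x))$, with $P$ monic of degree $n$, form an open subset $U\simeq\h/W\times\C^{n-1}$. Define $Z_c\subset X_n$ to be the scheme-theoretic closure of $\Spec\e L_c\times\C^{n-1}\subset U$.

\begin{theorem}\label{geom}
{\rm(i)} The scheme $Z_c$ is Cohen--Macaulay, with support $X_n^o$ and multiplicity $\Cat_{m,n}$. It has a resolution
$$
0\to\wedge^{n-1}\cB'\otimes\Sym^m\cB\to\dots\to\cB'\otimes\Sym^m\cB\to\Sym^m\cB\to\cO_{Z_c}\to0,
$$
and $H^i(Z_c,\cP\otimes\cL^k)=0$ for $i>0$, $k\ge0$.

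{\rm(ii)} For every $k\ge0$ there are canonical isomorphisms, the second one $W$-equivariant,
\begin{align*}
\gr\Hom_\C(\e L_{c+k},\e L_c)&\simeq H^0(Z_c,\cL^k),\\
\gr\Hom_\C(L_{c+k+1},\e L_c)&\simeq \sign\otimes H^0(Z_c,\cP\otimes\cL^k).
\end{align*}
Operators of order $j$ and $\bh$-weight $i-j$ correspond to sections of weight $q^it^j$.
\end{theorem}

\begin{remark}
If $m=1$, then $\e L_c=\C$ and $Z_c=X_n^o$. Up to duality, part (ii) then becomes the pair of conjectures in \cite[\S7.2]{BEG}. These were proved by Gordon and Stafford \cite{GS}, after Gordon \cite{Go} had treated the first case. For the comparison of the filtrations involved, see \cite{GORS,Ma1}. $\lozenge$
\end{remark}

\subsection{Diagonal coinvariants}
Haiman's polygraph ring $R(n,m)$ is the reduced coordinate ring of the set of $(p_1,\dots,p_n;z_1,\dots,z_m)\in(\C^2)^{n+m}$ such that each $z_j$ equals some $p_i$. Let $D_{n,m}$ be its quotient by the equations
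$$
\textstyle\sum_i p_i=0,\qquad \frac1n\sum_i f(p_i)=\frac1m\sum_j f(z_j)\quad\text{for all polynomials $f$ on }\C^2.
$$

\begin{theorem}\label{coinv}
{\rm(i)} One has $\dim D_{n,m}=n^{m-1}(m+n)^{n-1}$. For $\lambda\vdash m$, the multiplicity space of the corresponding simple $S_m$-module has $S_n$-Frobenius character $\sum_{\mu\vdash n}\omega_\mu\, s_\lambda[B_\mu]\,\widetilde H_\mu$, where the $\widetilde H_\mu$ are the modified Macdonald polynomials.

{\rm(ii)} One has $D_{n,m}^{S_m}=\C[\h\oplus\h^*]/(I_c^W\C[\h])^\sharp$. This ring has dimension $\Cat_{m,n}\cdot(m+n)^{n-1}$.
\end{theorem}

For $m=1$ the ring in (ii) is the ring of diagonal coinvariants, and the statement is Haiman's \cite{Ha3}.

\subsection{Higher tensor powers}
Let $C(z)=\Tr(z^{\bh},\e L)$. The polynomial $\chi_{m,n}(q,t)$ is symmetric in $q,t$, and $\chi_{m,n}(z,z^{-1})=C(z)^2$. So it is a symmetric two-variable refinement of the character of $(\e L)^{\otimes2}$. The conjectures of Gorsky, Gukov and Sto\v si\'c \cite{GGS} predict such a refinement for each tensor power, with a prescribed specialization.

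To describe it, take the spherical part of the simple quotient of the polynomial representation of $\hh_c(S_{nr})$. Let $N_r(q)$ be the Hilbert series of its quotient by the power sums of degrees $2,\dots,r$. By \cite{EGL}, this is, up to a power of $q$, an extreme coefficient of the reduced $S^r$-colored HOMFLY polynomial of the torus knot $T(m,n)$.

\begin{theorem}\label{knot}
Let $m,n\ge60$, and let $r$ be sufficiently large. There is no Laurent polynomial $K(z,u)$, with rational exponents and nonnegative coefficients, such that
$$
K(z,u)=K(z^{-1},u),\qquad K(z,1)=C(z)^r,
$$
and $K(q^{(r+1)/2},q)$ equals $N_r(q)$ or $N_r(q^{-1})$ up to a power of $q$. Consequently, no quadruply graded colored extension of the Khovanov--Rozansky homology of $T(m,n)$ has both the self-symmetry and the refined exponential growth conjectured in \cite{GGS}.
\end{theorem}

\subsection{Structure of the paper}
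In \S2 we construct a Koszul complex on the Hilbert scheme, show that coprimality makes it exact, and describe the global sections of the sheaf that it resolves. Their dimensions are computed in \S3. Theorems \ref{ann}, \ref{char}, \ref{geom} and \ref{coinv} are proved in \S4. The proof of Theorem \ref{knot}, in \S5, is independent of the rest.

\begin{remark}
Earlier work deals with filtrations on the module $L$; see \cite{Go,GS,GORS}, and \cite{Ma2} for its bigraded character at all $m/n$. The filtered algebra $\e\hh\e/\e J\e$ was known to be symmetric in $m$ and $n$, by \cite{CEE} and \cite[Theorem 1.10]{EGL}. We know of no earlier computation of its associated graded algebra when $m,n\ge3$.

The one deep input below is Haiman's work \cite{Ha2,Ha3}. Our complex generalizes his resolution of $X_n^o$ from \cite{Ha1}. Its form was suggested by the construction of $L$ in \cite{CEE}. The method does not give the ideal $\gr J\subset\C[\h\oplus\h^*]\#W$ itself, and it is limited to type $\mathbf A$. $\lozenge$
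\end{remark}

\section{The Koszul resolution}

In this section and the next, $a,b\ge1$ are coprime integers. We will use both $(a,b)=(m,n)$ and $(a,b)=(n,m)$. We write $L_{a/b}$ for the finite dimensional simple module over $\hh_{a/b}(S_b)$, and set $L_{a/1}=\C$.

\subsection{A presentation of the simple module}
Let $P(z)=\prod_{j=1}^b(z-x_j)$, where $\sum x_j=0$. Expand $P^{a/b}=z^a+\cdots$ as a Laurent series in $z^{-1}$, and let $Q_+$ be its polynomial part. Dunkl \cite{Du} showed that the polynomials $Q_+(x_j)$, which are the coefficients of $z^{-1}$ in $P^{a/b}/(z-x_j)$, are singular vectors of degree $a$ spanning a copy of the reflection representation. By the resolution in \cite[\S2.2]{BEG} (see also \cite[Theorem 1.8]{EGL}), they generate the maximal submodule. Thus
\begin{equation}\label{dunkl}
L_{a/b}=\C[x_1,\dots,x_b]\big/\big(\textstyle\sum_jx_j,\ Q_+(x_1),\dots,Q_+(x_b)\big).
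\end{equation}

For a monic polynomial $Q$, let $\pi_k(Q)$ be the $k$-th power sum of its roots. Equivalently, it is the trace of multiplication by $z^k$ modulo $Q$.

\begin{lemma}\label{pres}
Let $S$ be the commutative algebra generated by $x_1,\dots,x_b$ and by the coefficients of $Q=z^a+Q_2z^{a-2}+\dots+Q_a$, with relations
$$
Q(x_j)=0\quad(1\le j\le b),\qquad \textstyle\sum_jx_j^k=\frac ba\,\pi_k(Q)\quad(0<k<a).
$$
Then $S=L_{a/b}$, and $Q=P^{a/b}$ over $S$.
\end{lemma}

\begin{proof}
The first relations make $f\mapsto\sum_jf(x_j)-\frac ba\Tr f$ a well defined $S$-linear form on $S[z]/(Q)$. It vanishes on the basis $1,z,\dots,z^{a-1}$. So the second relations hold for all $k$. This says that $\log(P/z^b)=\frac ba\log(Q/z^a)$. Hence $\sum x_j=0$ and $Q=P^{a/b}=Q_+$, and $S$ is a quotient of \eqref{dunkl}.

Conversely, $Q_+/z^a$ agrees with $(P/z^b)^{a/b}$ modulo $z^{-a-1}$. Therefore $Q=Q_+$ satisfies all the relations in \eqref{dunkl}.
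\end{proof}

The next fact is due to Gorsky \cite{Gor}. We include the short argument.

\begin{lemma}\label{flip}
Let $R$ be generated by the coefficients of two monic polynomials $P,Q$ of degrees $b,a$, subject to $\pi_1(P)=\pi_1(Q)=0$ and $a\,\pi_k(P)=b\,\pi_k(Q)$ for all $k$. Then $\e L_{a/b}=R=\e L_{b/a}$.
\end{lemma}

\begin{proof}
By Lemma \ref{pres}, $R$ surjects onto both rings. Consider a complex solution of the equations with $k<a+b$. The measure $a\sum_{P(p)=0}\delta_p-b\sum_{Q(p)=0}\delta_p$, with roots counted with multiplicity, has at most $a+b$ atoms. Its moments of orders $0,\dots,a+b-1$ vanish, so it is zero. By coprimality, the multiplicity of each root of $P$ is divisible by $b$. Hence $P=z^b$ and $Q=z^a$.

Thus the equations of degrees $2,\dots,a+b-1$ form a regular sequence in variables of degrees $2,\dots,a$ and $2,\dots,b$. So $\dim R\le\Cat_{a,b}$, and \eqref{dims} completes the proof.
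\end{proof}

\subsection{Facts about the Hilbert scheme}\label{facts}
The variety $X=X_a$ is smooth of dimension $2a-2$. Its subvariety $X^o$ is irreducible of dimension $a-1$, by \cite{Br}. The bundle $\cB^{\otimes l}$ is the sheaf of functions on the $l$-th fiber power of the universal family, which parametrizes a subscheme together with points $z_1,\dots,z_l$ on it. The bundle $\cP$ is the sheaf of functions on the isospectral Hilbert scheme, which parametrizes a subscheme together with an ordering $p_1,\dots,p_a$ of its cycle. We have $\cP^{S_a}=\cO$.

We use the following results of Haiman, see \cite{Ha2} and \cite[Theorem 2.1 and \S3]{Ha3}.
\begin{itemize}
\item[(H1)] For all $l\ge0$ and $i>0$ one has $H^i(X,\cP\otimes\cB^{\otimes l})=0$. Moreover $H^0(X,\cP\otimes\cB^{\otimes l})=R(a,l)/(\sum p_i)$. In particular, every global section is a polynomial in the coordinates of the $p_i$ and $z_j$.
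\item[(H2)] The fiber $\cP_\mu$ at the monomial ideal $\mu$ has Frobenius character $\widetilde H_\mu$.
\item[(H3)] The equivariant Euler characteristic of a torus equivariant vector bundle $\cV$ is $\sum_{\mu\vdash a}(1-q)(1-t)[\cV_\mu]/w_\mu$, where $w_\mu$ is the denominator of $\omega_\mu$.
\end{itemize}
Haiman states them for the full Hilbert scheme. That scheme is $\C^2\times X$, and the bundles $\cB$, $\cP$ on it are pulled back from $X$, so the two forms are equivalent.

The open set $U\subset X$ consists of the ideals $(Q(x),\,y-\xi(x))$, where $Q$ is monic of degree $a$, $\xi=\sum_{k<a}\xi_kx^k$, and $\Tr x=\Tr\xi=0$. It meets $X^o$. The coefficients $Q_2,\dots,Q_a,\xi_1,\dots,\xi_{a-1}$ are coordinates on $U$. For a vector space $M$ we abbreviate $M[\xi_1,\dots,\xi_{a-1}]$ to $M[\xi]$. On $U$ we have $\cB=\cO[x]/(Q)$. The ring $\Gamma(U,\cP)$ is obtained from $\Gamma(U,\cO)$ by adjoining the ordered roots of $Q$; the second coordinate of $p_i$ is the value of $\xi$ at the first.

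\subsection{Construction of the resolution}
For a local section $f$ of $\cB$, let $f^{(j)}$ denote $f$ placed in the $j$-th factor of the algebra $\cB^{\otimes b}$. Put
$$
\theta(f)=f^{(1)}+\dots+f^{(b)}-\tfrac ba\Tr f .
$$
Since $\theta(1)=0$, this defines a map $\theta:\cB'\to\cB^{\otimes b}$. Let
$$
\cK_i=\wedge^i\cB'\otimes\cB^{\otimes b}\qquad(0\le i\le a-1)
$$
be its Koszul complex, and let $\cA=\cA_{a,b}$ be the quotient of $\cB^{\otimes b}$ by the ideal generated by $\theta(\cB')$. These objects are equivariant for the torus and for $S_b$.

\begin{proposition}\label{kos}
{\rm(i)} The complex $\cK_\bullet$ is a resolution of $\cA$. The sheaf $\cA$ is a Cohen--Macaulay $\cO_X$-module with support $X^o$.

{\rm(ii)} One has $\Gamma(U,\cA)=L_{a/b}[\xi]$. In this ring the point $z_j$ has coordinates $(x_j,\xi(x_j))$, and $\xi_0$ is determined by $\sum_j\xi(x_j)=0$.
\end{proposition}

\begin{proof}
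The scheme $Y=\Spec_X\cB^{\otimes b}$ is finite and flat over $X$. Hence it is Cohen--Macaulay of pure dimension $2a-2$. A closed point of $Y$ is a subscheme, with cycle $\sum_p\nu_p\,p$, together with points $z_1,\dots,z_b$ in its support. At this point $\theta(f)$ has the value
$$
\textstyle\sum_jf(z_j)-\frac ba\sum_p\nu_pf(p).
$$
It vanishes for all $f$ if and only if each $p$ occurs exactly $b\nu_p/a$ times among the $z_j$. As $a$ and $b$ are coprime, this forces $a\mid\nu_p$. So the subscheme is concentrated at one point, which is the origin. Conversely, $\theta$ vanishes at all such points.

The zero locus of $\theta$ therefore maps bijectively onto $X^o$. Its codimension in $Y$ is $a-1$, the rank of $\cB'$. So $\theta$ is locally given by a regular sequence, and $\cK_\bullet$ is a resolution. Its length equals the codimension of the support of $\cA$, so $\cA$ is Cohen--Macaulay.

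On $U$ we have $\cB^{\otimes b}=\cO[x_1,\dots,x_b]/(Q(x_1),\dots,Q(x_b))$, and $\cB'$ has the basis $x,\dots,x^{a-1}$. Thus (ii) follows from Lemma \ref{pres} and the relation $\theta(\xi)=0$.
\end{proof}

\begin{corollary}\label{sections}
Let $\cV$ be a direct summand of $\cP\otimes\cB^{\otimes l}$. Then:

{\rm(i)} $H^i(X,\cA\otimes\cV)=0$ for $i>0$;

{\rm(ii)} $H^0(\cK_1\otimes\cV)\to H^0(\cK_0\otimes\cV)\to H^0(\cA\otimes\cV)\to0$ is exact;

{\rm(iii)} the restriction $H^0(X,\cA\otimes\cV)\to\Gamma(U,\cA\otimes\cV)$ is injective.
\end{corollary}

\begin{proof}
The trace splits $\cB$ as $\cO\oplus\cB'$. So each $\cK_i\otimes\cV$ is a summand of some $\cP\otimes\cB^{\otimes l'}$, and is acyclic by (H1). By descending induction, the images of all the differentials are acyclic, and so is $\cA\otimes\cV$. This gives (i) and (ii).

A Cohen--Macaulay sheaf has no embedded points. Since $X^o$ is irreducible, the only associated point of $\cA\otimes\cV$ is the generic point of $X^o$. It lies in $U$, which gives (iii).
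\end{proof}

\section{Characters and dimensions}

The alternating sum of the characters of the fibers $\wedge^i\cB'_\mu$ is the product over boxes in the numerator of $\omega_\mu$. Hence (H3) and Corollary \ref{sections}(i) give the following. Let $\cV$ be $\cL^k$ or $\cP\otimes\cL^k$, with $k\ge0$, and let $\lambda\vdash b$. Then the multiplicity space of the $S_b$-module $\lambda$ in $H^0(X,\cA\otimes\cV)$ has character
\begin{equation}\label{AB}
\sum_{\mu\vdash a}\omega_\mu\,s_\lambda[B_\mu]\,[\cV_\mu].
\end{equation}
Note that $[\cL_\mu]=e_a[B_\mu]$. The space is finite dimensional because $X^o$ is projective. To find its dimension we set $t=q^{-1}$.

Write $\{N\}=q^{-(N-1)/2}+\dots+q^{(N-1)/2}$ and $(q)_i=(1-q)\cdots(1-q^i)$.

\begin{lemma}\label{hooks}
Let $f$ be a homogeneous symmetric function of degree $N\ge1$. At $t=q^{-1}$ one has
$$
\sum_{\mu\vdash a}\omega_\mu f[B_\mu]=\frac{f[\{a\}]}{\{a\}}\cdot\frac{h_{a-1}[\{N+1\}]}{\{a\}},\qquad
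\sum_{\mu\vdash a}\omega_\mu f[B_\mu]\,[\cP_\mu]=\frac{f[\{a\}]}{\{a\}}\cdot\{N+a\}^{a-1}.
$$
\end{lemma}

\begin{proof}
At $t=q^{-1}$ the denominator $w_\mu$ becomes $\prod(1-q^h)(1-q^{-h})\neq0$, where $h$ runs over the hook lengths. The numerator of $\omega_\mu$ vanishes if $(1,1)\in\mu$. So only hooks contribute. For the hook with arm $i$ and leg $j$, where $i+j=a-1$, we get
$$
\omega_\mu=\frac1{\{a\}^2\,(q^{-1})_i\,(q)_j},\qquad f[B_\mu]=q^{N(i-j)/2}f[\{a\}].
$$
Since $h_j[1/(1-q)]=1/(q)_j$,
$$
\sum_{i+j=a-1}\frac{q^{N(i-j)/2}}{(q^{-1})_i\,(q)_j}
=h_{a-1}\Big[\frac{q^{N/2}}{1-q^{-1}}+\frac{q^{-N/2}}{1-q}\Big]=h_{a-1}[\{N+1\}].
$$
This proves the first formula.

For the second, use (H2) and the standard specialization $\widetilde H_\mu[Z;q,q^{-1}]=s_\mu[\frac Z{1-q}]/s_\mu[\frac1{1-q}]$. For our hook it gives
$$
[\cP_\mu]=\binom{a-1}j\,q^{-j(j+1)/2}\,\frac{(1-q^a)(q)_i(q)_j}{(1-q)^a}.
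$$
As $(q)_i/(q^{-1})_i=(-1)^iq^{i(i+1)/2}$, it follows that
$$
\omega_\mu[\cP_\mu]=\binom{a-1}j\frac{(-1)^iq^{a(i-j)/2}}{\{a\}\,(q^{-1/2}-q^{1/2})^{a-1}}.
$$
Now apply the binomial theorem.
\end{proof}

Take $f=h_1^b$ or $f=h_be_a^k$, and let $q\to1$. We obtain:

\begin{corollary}\label{count}
Writing $h^0$ for $\dim H^0(X,-)$, one has for $k\ge0$
\begin{align*}
h^0(\cA)&=a^{b-1}\Cat_{b,a}, & h^0(\cA^{S_b}\otimes\cL^k)&=\Cat_{b,a}\cdot\Cat_{b+ka,a},\\
h^0(\cA\otimes\cP)&=a^{b-1}(a+b)^{a-1}, & h^0(\cA^{S_b}\otimes\cP\otimes\cL^k)&=\Cat_{b,a}\cdot(b+ka+a)^{a-1}.
\end{align*}
\end{corollary}

\section{Symbols and the proofs of the main theorems}

\subsection{Symbols}\label{symb}
For $\xi\in\C[z]$, choose $\eta$ with $\eta'=\xi$ and put $f_\xi=\sum_i\eta(x_i)\in A$. For $T\in\Diff^l(M,M')$ define
$$
\sigma_l(T)(\xi)=\tfrac1{l!}\,[\dots[[T,f_\xi],f_\xi],\dots,f_\xi]\ \in\ \Hom_A(M,M')\qquad(l\text{ brackets}).
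$$
The $l$-fold commutator of $T$ with $f_1,\dots,f_l\in A$ is symmetric, and is a derivation in each $f_i$. The $f_\xi$ with $\deg\xi<n$ generate $A$. Hence, by polarization, the maps $\sigma_l$ define an embedding
\begin{equation}\label{emb}
\textstyle\bigoplus_l\Diff^l(M,M')/\Diff^{l-1}(M,M')\ \hookrightarrow\ \Hom_A(M,M')[\xi_1,\dots,\xi_{n-1}].
\end{equation}
By the Leibniz rule, the symbol of a composite is the composite of the symbols.

In $\hh$, the element $f_\xi$ commutes with $W$ and with the $x_i$, and $[y_i,f_\xi]=\ev_\xi(y_i)$. Let $u\in\C[\h\oplus\h^*]$ be homogeneous of degree $l$ in $y$, and let $\hat u\in F_l\hh$ be its lift with all the $x_i$ on the left. Then
\begin{equation}\label{bracket}
\tfrac1{l!}\,[\dots[\hat u,f_\xi],\dots,f_\xi]=\ev_\xi(u)\qquad(l\text{ brackets}),
\end{equation}
while $l$ brackets with elements of $A$ kill $F_{l-1}\hh$.

\subsection{Proof of Theorem \ref{ann}}\label{proofann}
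Take $(a,b)=(m,n)$. So we work on the Hilbert scheme of $m$ points, with $n$ marked points $z_i=(x_i,y_i)$.

By (H1) and Weyl's theorem on polarized power sums, the algebra $H^0(\cB^{\otimes n})$ is generated by the $x_i,y_i$ and by the traces $\Tr f$ of polynomials $f$ on $\C^2$. In $\cA$ we have $\Tr f=c\sum_if(z_i)$; in particular $\sum z_i=0$. By Corollary \ref{sections}(ii), the map $\C[\h\oplus\h^*]\to H^0(X_m,\cA)$ is therefore surjective.

By Corollary \ref{sections}(iii) and Proposition \ref{kos}(ii), its kernel consists of those $u$ for which $\ev_\xi(u)=0$ in $L[\xi_1,\dots,\xi_{m-1}]$. Any $u\in I_c^\sharp$ has this property. Conversely, any $\xi\in\C[z]$ is congruent modulo $Q$ to a polynomial of degree $<m$ with coefficients in $L$, and $Q(x_i)=0$ in $L$. So any $u$ with this property lies in $I_c^\sharp$. Together with Corollary \ref{count}, this proves
\begin{equation}\label{key}
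\C[\h\oplus\h^*]/I_c^\sharp\simeq H^0(X_m,\cA_{m,n}),\qquad \operatorname{codim}I_c^\sharp=m^{n-1}\Cat_{m,n}.
\end{equation}

Now let $u$ be the leading term of an element of $J\e\cap F_l\hh\e$. Since $J$ is a two-sided ideal, \eqref{bracket} shows that $\ev_\xi(u)\e\in J$. Applying this element to $1\in L$, we get $\ev_\xi(u)\in I_c$. Hence $\gr(J\e)\subset I_c^\sharp$. On the other hand, $\hh\e/J\e=\Hom_\C(\e L,L)$ has dimension $m^{n-1}\Cat_{m,n}$ by \eqref{dims}. Comparison with \eqref{key} proves (i).

The image of $F_k\hh\e$ is contained in $\Diff^k(\e L,L)$. Conversely, let $T\ne0$ be a linear map $\e L\to L$. Represent it by an element of $F_l\hh\e$ with $l$ minimal, and let $u$ be the leading term of that element. By minimality, $u\notin\gr(J\e)=I_c^\sharp$. So $\sigma_l(T)(\xi)\ne0$ for some $\xi$, and $T\notin\Diff^{l-1}(\e L,L)$. This proves (ii). \qed

\subsection{Proof of Theorem \ref{geom}}\label{proofgeom}
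Now take $(a,b)=(n,m)$. The algebra $(\cB^{\otimes m})^{S_m}$ is generated over $\cO$ by the sums $\sum_jf^{(j)}$, and in $\cA$ these equal $c\Tr f$. So $\cA^{S_m}$ is the structure sheaf of a closed subscheme of $X_n$. By Proposition \ref{kos}(ii) and Lemma \ref{flip},
$$
\Gamma(U,\cA^{S_m})=\e L_{n/m}[\xi]=\e L_c[\xi]
$$
as a quotient of $\Gamma(U,\cO)=A[\xi]$. Being a summand of $\cA$, the sheaf $\cA^{S_m}$ is Cohen--Macaulay, and its only associated point lies in $U$. Hence $\cA^{S_m}=\cO_{Z_c}$. Part (i) follows by taking $S_m$-invariants in Proposition \ref{kos} and Corollary \ref{sections}.

To prove (ii), we realize both sides inside the space of sections over $U$. Let $\Delta\in\C[\h]$ be the Vandermonde determinant, and trivialize $\cL$ on $U$ by $1\wedge x\wedge\dots\wedge x^{n-1}$. Let $\mathsf A\subset\C[\h\oplus\h^*]$ be the space of alternating polynomials. Let $\mathsf A^k$ be the span of their $k$-fold products, with $\mathsf A^0=\C[\h\oplus\h^*]^W$.

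The bundle $\cL^k$ is a summand of $\cB^{\otimes nk}$. By (H1) and Corollary \ref{sections}(ii), the space $H^0(Z_c,\cP\otimes\cL^k)$ is thus spanned by products of a polynomial in the $p_i$, a symmetric polynomial in the $z_j$, and $k$ sections $f_1\wedge\dots\wedge f_n$ with polynomial $f_i$. In $\cA$, symmetric polynomials in the $z_j$ are symmetric polynomials in the $p_i$. On $U$, the section $f_1\wedge\dots\wedge f_n$ is $\det(f_i(p_j))/\Delta$. So Corollary \ref{sections}(iii) identifies
\begin{equation}\label{V}
\begin{aligned}
H^0(Z_c,\cL^k)&=\{\ev_\xi(w)/\Delta^k: w\in\mathsf A^k\}\ \subset\ \e L_c[\xi],\\
H^0(Z_c,\cP\otimes\cL^k)&=\{\ev_\xi(w)/\Delta^k: w\in\mathsf A^k\,\C[\h\oplus\h^*]\}\ \subset\ (\C[\h]\otimes_A\e L_c)[\xi].
\end{aligned}
\end{equation}

Next we produce operators with these symbols. The shift isomorphism of \cite[\S4.3]{BEG} says that $\Delta^{-1}(\e_-\hh_{c+1}\e_-)\Delta=\e\hh_c\e$ as operators on $A$. The module $\e_-L_{c+1}$ is nonzero by the character formula in \cite[\S1.4]{BEG}, so it is simple. Thus both $\Delta^{-1}\e_-I_{c+1}$ and $\e I_c$ are maximal graded $\e\hh_c\e$-submodules of $A$. There is only one such submodule, since a proper graded submodule has no elements of degree zero. Hence
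$$
\Delta^{-1}\e_-I_{c+1}=\e I_c .
$$
It follows that for $u\in\C[\h\oplus\h^*]$, with lift $\hat u\in\hh_{c+1}$, the operator $\Delta^{-1}\e_-\hat u:\C[\h]\to A$ induces a map $L_{c+1}\to\e L_c$. If $u$ has degree $l$ in $y$, this operator has order $\le l$. By \eqref{bracket}, its symbol is
$$
g\mapsto\Delta^{-1}\e_-\big(\ev_\xi(u)\,g\big).
$$
If $u$ is alternating, the symbol of its restriction to $A$ is multiplication by $\ev_\xi(u)/\Delta$.

Compose $k$ such restrictions, for the parameters $c+k,\dots,c+1$. (If $k=0$, use $\e\hh_c\e$ instead.) We see that the image of the embedding \eqref{emb},
$$
\gr\Hom_\C(\e L_{c+k},\e L_c)\hookrightarrow\Hom_A(A,\e L_c)[\xi]=\e L_c[\xi],
$$
contains the first space in \eqref{V}. By \eqref{dims} and Corollary \ref{count}, both spaces have dimension $\Cat_{m,n}\Cat_{m+kn,n}$. So they coincide.

For the second isomorphism, recall that $(g,g')\mapsto\Delta^{-1}\e_-(gg')$ is a perfect $A$-bilinear pairing on $\C[\h]$. It identifies $\Hom_A(\C[\h],\e L_c)$ with $\sign\otimes\C[\h]\otimes_A\e L_c$. Precompose the operators just constructed with $\Delta^{-1}\e_-\hat u$, where $u$ is arbitrary and $\hat u\in\hh_{c+k+1}$. We see that the image of $\gr\Hom_\C(L_{c+k+1},\e L_c)$ under \eqref{emb} contains the second space in \eqref{V}. Both have dimension $\Cat_{m,n}\,(m+kn+n)^{n-1}$, so again they coincide.

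Finally, the lowest $\bh$-weight of $L_c$ is $-(m-1)(n-1)/2$. It exceeds that of $L_{c+1}$ by $\deg\Delta$. So if $u$ has bidegree $(i,j)$, then $\Delta^{-1}\e_-\hat u$ has $\bh$-weight $i-j$. This gives the assertion on gradings. \qed

\subsection{Proof of Theorems \ref{char} and \ref{coinv}}
The first statement of Theorem \ref{char} follows from Theorem \ref{ann}(i), \eqref{key} and \eqref{AB}. The case $\lambda=(n)$ is the first expression for $\chi_{m,n}$. By Theorem \ref{ann}(ii) and Theorem \ref{geom}(ii) with $k=0$, we also have $\gr(\e\hh\e/\e J\e)\simeq H^0(Z_c,\cO)$. Formula \eqref{AB} with $(a,b)=(n,m)$ then gives the second expression.

Keep $(a,b)=(n,m)$. By (H1) with $l=m+1$, the image of $H^0(\cK_1\otimes\cP)$ in $H^0(\cK_0\otimes\cP)=R(n,m)/(\sum p_i)$ is the ideal generated by the $\theta(f)$ with $f$ a polynomial. So Corollary \ref{sections}(ii) gives $D_{n,m}=H^0(X_n,\cA\otimes\cP)$. Theorem \ref{coinv}(i) now follows from \eqref{AB}, (H2) and Corollary \ref{count}.

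Taking $S_m$-invariants, we get $D_{n,m}^{S_m}=H^0(Z_c,\cP)$. By \eqref{V}, this is the quotient of $\C[\h\oplus\h^*]$ by the ideal of those $u$ with $\ev_\xi(u)\in I_c^W\C[\h]$ whenever $\deg\xi<n$. As in \S\ref{proofann}, division of $\xi$ by $\prod(z-x_i)$ removes the bound on the degree. With Corollary \ref{count}, this proves (ii). \qed

\section{Connection to colored knot homology}

\subsection{The conjectures of Gorsky, Gukov and Sto\v si\'c}\label{ggs}
For a torus knot and the color $S^r$, the paper \cite[\S\S1, 3]{GGS} predicts a finite dimensional vector space with four gradings $(\mathsf a,\mathsf q,\mathsf t_r,\mathsf t_c)$. For $r=1$ it is the reduced Khovanov--Rozansky homology, with $\mathsf t_r=\mathsf t_c$. Put $\mathsf Q=\mathsf q+\mathsf t_r-\mathsf t_c$. The following three properties are among those conjectured.
\begin{itemize}
\item[(a)] The Euler characteristic with respect to $\mathsf t_r$ is the reduced $S^r$-colored HOMFLY polynomial.
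\item[(b)] \emph{Self-symmetry.} Dimensions are invariant under
$$(\mathsf a,\mathsf Q,\mathsf t_r,\mathsf t_c)\mapsto(\mathsf a,-\mathsf Q,\mathsf t_r-\mathsf Q,\mathsf t_c-r\mathsf Q).$$
\item[(c)] \emph{Refined exponential growth.} The Poincar\'e polynomial in the gradings $(\mathsf a,\mathsf Q,\mathsf t_r)$ is the $r$-th power of the one for $r=1$.
\end{itemize}

We check that these properties would produce a polynomial $K$ as in Theorem \ref{knot}. For $r=1$, consider the extreme $\mathsf a$-degree that corresponds to $\e L$. By Mellit's theorem \cite{Me}, the homology there lies in homological degrees of one parity. So its character in the grading $\mathsf q/2$ is $C$. By (c), the corresponding extreme part for the color $S^r$ also has one parity of $\mathsf t_r$, and its character in $\mathsf Q/2$ is $C^r$. By (a) and \cite[Theorem 1.2 and Corollary 1.5]{EGL}, its character in $\mathsf q/2$ is $N_r(q^{\pm1})$ up to a power of $q$; the sign depends on conventions. The involution in (b) changes the sign of $\mathsf Q$ and preserves $\mathsf q-\frac{r+1}2\mathsf Q$. So we can take for $K$ the Poincar\'e polynomial of this part in the gradings $\frac12\mathsf Q$ and $\frac12(\mathsf q-\frac{r+1}2\mathsf Q)$.

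It remains to prove the first assertion of Theorem \ref{knot}. We do this by comparing variances.

\subsection{The variance of $N_r$}
For a Laurent polynomial $N$ with $N(1)\neq0$, let $\Var N$ be the second derivative of $\log N(e^{-\epsilon})$ at $\epsilon=0$. If the coefficients of $N$ are nonnegative, this is the variance of the exponent. It does not change under $q\mapsto q^{-1}$ or under multiplication by a monomial. Put
$$
b_k=\frac{(km+kn-1)!}{(km)!\,(kn)!},\qquad v=\frac23\,\frac{b_3}{b_1^3}-\frac{b_2^2}{b_1^4}+\frac1{36}.
$$

\begin{proposition}\label{var}
For fixed $m,n$ one has $\Var N_r=v\,r^3+O(r^2)$.
\end{proposition}

\begin{proof}
Set $q=e^{-\epsilon}$. In this proof $p_j$ denotes a power sum symmetric function, and $p_\sigma$ is the product of the $p_j$ over the cycle lengths of a permutation $\sigma$. Define an operator by $\kappa\,p_\sigma=\sum_\tau p_{\tau\sigma}$, where $\tau$ runs over transpositions. Its eigenvalue on a Schur function is the sum of the contents. Let $\rho$ be the specialization $p_j\mapsto(1-q^j)^{-1}$. By \cite[Theorems 1.2 and 1.4]{EGL}, after multiplying each $N_r$ by a power of $q$, we have
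$$
G(w):=\sum_{r\ge0}\frac{N_r(q)}{(q)_r}\,w^r=\rho\,e^{c\epsilon\kappa}\exp\Big(\sum_{k\ge1}\frac{w^kp_{nk}}k\Big).
$$

The right side is a sum over tuples $(\sigma,\tau_1,\dots,\tau_d)$, where all cycle lengths of $\sigma$ are divisible by $n$ and the $\tau_i$ are transpositions. By the exponential formula, $\log G=\sum_kF_k(\epsilon)w^k$ is the same sum restricted to tuples that generate a transitive group. Suppose that $\sigma$ has $\ell$ cycles and $\tau_1\cdots\tau_d\sigma$ has $\ell'$ cycles. The tuple contributes a term of order $\epsilon^{d-\ell'}$. For a transitive tuple, the Riemann--Hurwitz formula gives $d\ge\ell+\ell'-2$. So only $\ell=1$ can contribute a pole, and
$$
F_k=\tfrac1k\,\rho\,e^{c\epsilon\kappa}p_{nk}+O(1).
$$
Write $p_{nk}$ as an alternating sum of hook Schur functions and use the $q$-binomial theorem. This gives
$$
\rho\,e^{c\epsilon\kappa}p_{nk}=q^{-mk(nk-1)/2}\,\frac{\prod_{j=1}^{nk-1}(1-q^{mk+j})}{(q)_{nk}}=\frac{b_k}\epsilon+O(1).
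$$

In particular $F_k/F_1^k=O(\epsilon^{k-1})$. Let $r^{\underline j}=r(r-1)\cdots(r-j+1)$. Taking the coefficient of $w^r$ in $G$, we get
$$
N_r=(q)_r\,\frac{F_1^r}{r!}\Big(1+r^{\underline2}\,\frac{F_2}{F_1^2}+r^{\underline3}\,\frac{F_3}{F_1^3}+r^{\underline4}\,\frac{F_2^2}{2F_1^4}+O(\epsilon^3)\Big).
$$
We need the coefficient of $\epsilon^2$ in the logarithm. The factor $(q)_r$ contributes $\sum_{j\le r}j^2/24=r^3/72+O(r^2)$. The factor $F_1^r$ contributes $O(r)$. With $\alpha=b_2/(2b_1^2)$ and $\beta=b_3/(3b_1^3)$, the last factor contributes
$$
\beta\,r^{\underline3}+\tfrac12\alpha^2\big(r^{\underline4}-(r^{\underline2})^2\big)+O(r^2)=(\beta-2\alpha^2)\,r^3+O(r^2).
$$
The variance is twice the total.
\end{proof}

For the trefoil, $(b_1,b_2,b_3)=(2,21,\frac{1001}3)$ and $v=\frac{13}{48}$. This agrees with the known formula $N_r=\sum_kq^{k(r+1)}\binom rk_q$.

\subsection{Proof of Theorem \ref{knot}}
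Suppose that $K$ exists. Regard $K/K(1,1)$ as the joint distribution of the exponents of $z$ and $u$. The symmetry $z\mapsto z^{-1}$ makes them uncorrelated. Hence
$$
\Var N_r\ \ge\ \Big(\frac{r+1}2\Big)^2\,r\,\Var C .
$$
By \cite[\S1.5]{BEG}, $C(z)$ is a monomial times $\prod_{i=2}^n(1-z^{m+i-1})/(1-z^i)$. So $\Var C=\frac1{12}(m-1)(n-1)(m+n+1)$. In view of Proposition \ref{var}, it suffices to show that for $m,n\ge60$
\begin{equation}\label{ineq}
v\ <\ v_0:=\tfrac1{48}(m-1)(n-1)(m+n+1).
\end{equation}

Put $D=mn(m+n)$ and $\gamma=\frac1{12}\big(\frac1m+\frac1n-\frac1{m+n}\big)$. Then $v_0=D\big(\frac1{48}-\frac\gamma4\big)+\frac1{48}$. Since $\gamma$ decreases in $m$ and in $n$, we have $0<\gamma\le\frac1{480}$. Stirling's formula reads $l!=\sqrt{2\pi l}\,(l/e)^l\exp(\frac1{12l}-\eta_l)$ with $0<\eta_l<\frac1{360\,l^3}$. It gives
$$
b_k=\frac{E^k}{k^{3/2}\sqrt{2\pi D}}\,\exp\Big(-\frac\gamma k+\delta_k\Big),\qquad |\delta_k|<3\cdot10^{-8},
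$$
where $E=(m+n)^{m+n}/(m^mn^n)$. Substituting, and using $D\ge432000$, we find
$$
\frac{v-v_0}D<\phi(\gamma)+10^{-6},\qquad\text{where}\quad
\phi(\gamma)=\frac{4\pi}{9\sqrt3}\,e^{8\gamma/3}-\frac\pi4\,e^{3\gamma}-\frac1{48}+\frac\gamma4 .
$$
Here $\frac{4\pi}{9\sqrt3}=0.8061330\ldots$ and $\frac\pi4=0.7853981\ldots$. So $\phi(0)<-9.8\cdot10^{-5}$, $\phi'(0)<0.0435$, and $\phi''<0$ on $[0,\infty)$. Therefore
$$
\phi(\gamma)<-9.8\cdot10^{-5}+\frac{0.0435}{480}<-7\cdot10^{-6}.
$$
This proves \eqref{ineq}, and with it the theorem. \qed

\begin{remark}
As $m,n\to\infty$, the ratio $v/v_0$ tends to $48\big(\frac{4\pi}{9\sqrt3}-\frac\pi4\big)=0.995\ldots$. For $T(2,3)$ it is $13/12$, and for $T(3,4)$ it is $1.06\ldots$. So this obstruction is not visible in the smallest examples. $\lozenge$
\end{remark}

\end{document}
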